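\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Discriminants of complex reflection groups]{The Bernstein--Sato polynomial of the discriminant of a complex reflection group}
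\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Bernstein--Sato polynomial, multiplicities included, of the discriminant of every finite complex reflection group.
\end{abstract}

\maketitle

\section{Introduction and notation}

Let $V$ be a complex vector space of dimension $n\ge1$ and $W\subset\mathrm{GL}(V)$ a finite group generated by reflections. For each mirror $H$ we choose a linear form $\ell_H$ with kernel $H$, and we write $e_H$ for the order of the pointwise stabilizer of $H$. Put
\[
\Delta=\prod_H\ell_H^{e_H},\qquad J=\prod_H\ell_H^{e_H-1}.
\]
The quotient $X=V/W$ is an affine space with homogeneous coordinates of degrees $d_1,\dots,d_n$, and its volume form pulls back to a constant multiple of $J\,dx$. The \emph{discriminant} $\Delta$ is a reduced polynomial on $X$. We denote by $j:U\to X$ the inclusion of the set $\{\Delta\ne0\}$.

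A \emph{parabolic subgroup} $P$ is the stabilizer of a point of $V$. It is a reflection group on $V/V^P$, of rank $n_P$, and $X_P$, $U_P$, $\Delta_P$, $J_P$ refer to this action. The image in $X$ of the points with stabilizer $P$ is the \emph{stratum} of $P$. Near a point of this stratum, $X$ is the product of a neighbourhood of $0$ in $X_P$ with a ball, and $\Delta$ is a unit times $\Delta_P$.

The \emph{Bernstein--Sato polynomial} $b_W(s)$ is the monic polynomial of least degree such that
\[
b_W(s)\,\Delta^s\in\cD_X[s]\,\Delta^{s+1},
\]
where $\cD_X$ is the ring of differential operators on $X$. For $d\ge2$ we set
\[
\Psi_d(s)=\prod_{0<k<d,\ \gcd(k,d)=1}\Bigl(s+\frac12+\frac kd\Bigr).
\]

For a finite Coxeter group, Yano and Sekiguchi \cite{YS} conjectured, and Opdam \cite{O1,O2} proved, that
\begin{equation}\label{eq:opdam}
b_W(s)=\prod_{i=1}^n\prod_{k=1}^{d_i-1}\Bigl(s+\frac12+\frac k{d_i}\Bigr)
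=\prod_{d\ge2}\Psi_d^{\#\{i\,:\,d\mid d_i\}}.
\end{equation}
This also settles the Shephard groups, whose discriminants are those of Coxeter groups \cite{OS}. For the other complex reflection groups, Denef and Loeser \cite{DL} found the zeta function of the monodromy of $\Delta$, and the homology of the Milnor fibre was computed in many cases by Callegaro and Marin \cite{CM} and by Garnier \cite{G}. These invariants do not by themselves give the multiplicities of the roots of $b_W$. To our knowledge $b_W$ has not been determined for these groups, apart from cases of small rank.

In this paper we find $b_W$ for all $W$. In Section~\ref{sec:prop} we show that $b_W$ is a product of powers of the $\Psi_d$, and we interpret the exponents as lengths of weight filtrations (Proposition~\ref{prop:weights}). In Section~\ref{sec:imprim} we compute them for the infinite series $G(pe,e,n)$ by means of Dunkl operators (Theorem~\ref{thm:imprim}). Section~\ref{sec:origin} compares $W$ with its parabolic subgroups, and Section~\ref{sec:exc} applies this comparison to the exceptional groups (Theorem~\ref{thm:exc}). Formula \eqref{eq:opdam} turns out to be false for $G(e,e,n)$ with $e,n\ge3$ and for $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$, $G_{34}$, although these groups are generated by $n$ reflections of order two (Corollary~\ref{cor:fail}).

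\section{Properties of $b_W$}\label{sec:prop}

\begin{prop}\label{prop:roots}
The roots of $b_W$ are rational and lie in $(-\frac32,-\frac12)$.
\end{prop}

\begin{proof}
The roots are rational by \cite{Ka}, and the largest one is the negative of the log canonical threshold \cite{Ko}. The density $|\Delta|^{-2\alpha}$ on $X$ pulls back to
$\prod_H|\ell_H|^{2(e_H-1-\alpha e_H)}$ on $V$. All the exponents are nonnegative at $\alpha=\frac12$, so this function is locally integrable for $\alpha$ slightly larger than $\frac12$. Thus all roots are smaller than $-\frac12$.

The divisor $\Delta=0$ is free \cite{Te}, and it is locally quasi-homogeneous by the local description in the introduction. For such divisors one has $b(s)=\pm b(-s-2)$, by \cite{CN} and \cite{N}. This gives the lower bound.
\end{proof}

\subsection*{Nearby cycles}
Throughout the paper $c\in(0,1)$ is a rational number with denominator $d$, and
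\[
\alpha=\tfrac12+c,\qquad\lambda=e^{2\pi i\alpha}.
\]
Thus $-\lambda$ has order $d$. Let $\cL$ be the local system of horizontal sections of $\cO_U\Delta^{-\alpha}$. The perverse sheaf $\cM=Rj_*\cL[n]$ carries a weight filtration \cite{S}. We write $\cG_r$, $r\ge0$, for its graded piece of weight $n+r$.

We recall two facts from \cite{B,BB,S}. Let $R=\C[\eps]_{(\eps)}$, let $f$ be a regular function on a smooth variety, and put $\cD_R=\cD\otimes R$.

\smallskip\noindent(N1) Let $\cN$ be a regular holonomic module on $\{f\neq0\}$, generated by a section $u$. For large integers $M$, the modules $\cD_Rf^{\eps+M}u\subset\cD_Rf^{\eps-M}u$ do not depend on $M$. Their quotient is the module of unipotent nearby cycles of $\cN$, and $\eps$ acts on it as a nonzero multiple of the logarithm of the monodromy. This construction commutes with direct images by finite maps. We call the least $r\ge0$ such that $\eps^r$ kills the quotient the \emph{nilpotency order} of $\cN$ along $f$.

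\smallskip\noindent(N2) The nilpotency order of $\cO_U\Delta^{-\alpha}$ along $\Delta$ is the largest $r$ such that $\cG_r\ne0$. Indeed, $\cM/\cG_0$ is the cokernel of $\eps$, and for $r\geq1$ the piece $\cG_r$ is the primitive part belonging to the Jordan blocks of size $r$.

\begin{prop}\label{prop:weights}
The multiplicity of $-\alpha$ as a root of $b_W$ is the largest $r$ such that $\cG_r\ne0$. It depends only on $d$. If we denote it by $m_W(d)$, then
\[
b_W=\prod_{d\ge2}\Psi_d^{m_W(d)}.
\]
\end{prop}

\begin{proof}
Put $s=-\alpha+\eps$. By definition, the multiplicity is the least $r$ such that $\eps^r$ kills $\cD_R\Delta^s/\cD_R\Delta^{s+1}$. By Proposition~\ref{prop:roots}, $b_W(s+k)$ is a unit of $R$ for every integer $k\ne0$. Hence $\cD_R\Delta^s=\cD_R\Delta^{s-M}$ and $\cD_R\Delta^{s+1}=\cD_R\Delta^{s+M}$ for all $M\ge1$. So the multiplicity is the nilpotency order, and (N2) applies.

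The nearby cycles of the constant sheaf and their monodromy are defined over $\Q$. Galois conjugate eigenvalues $\lambda$ therefore have the same nilpotency order. The product formula now follows from Proposition~\ref{prop:roots}.
\end{proof}

Let $m'_W(d)$ be the maximum of $m_P(d)$ over the proper parabolic subgroups $P$, with $m_P=0$ for the trivial group.

\begin{cor}\label{cor:local}
{\rm(a)} The largest $r$ such that $\cG_r$ is nonzero on $X\smallsetminus(V^W/W)$ is $m'_W(d)$. In particular $m_W(d)\ge m'_W(d)$.

\noindent{\rm(b)} We have $m_{W_1\times W_2}=m_{W_1}+m_{W_2}$, that is, $b_{W_1\times W_2}=b_{W_1}b_{W_2}$.
\end{cor}

\begin{proof}
Part (a) follows from the local product structure. In (b), the sheaf $\cM$ is the external product of the sheaves of the two factors, and weights add.
\end{proof}

We may therefore assume $W$ irreducible. In suitable basic invariants its discriminant is then that of a Coxeter group, of a group $G(pe,e,n)$, or of one of
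\begin{equation}\label{eq:list}
G_{12},\ G_{13},\ G_{22},\ G_{24},\ G_{27},\ G_{29},\ G_{31},\ G_{33},\ G_{34},
\end{equation}
see \cite{OS,BMR,Be}. All reflections of the groups \eqref{eq:list} have order two.

\section{The groups $G(pe,e,n)$}\label{sec:imprim}

Let $y_1,\dots,y_n$ be the elementary symmetric functions of $u_1,\dots,u_n$, where $n\geq2$. Let $Y=\operatorname{Spec}\C[y]$ and $\dd=\prod_{i<k}(u_i-u_k)^2$. Put
\[
w(a,\gamma)=y_n^{a-1}\,\dd^{\gamma-1/2}.
\]
Let $\Omega\subset Y(\mathbb R)$ be the image of $\{u_1>\dots>u_n>0\}$. The Laguerre form of Selberg's integral reads
\begin{equation}\label{eq:selberg}
S(a,\gamma):=\int_\Omega e^{-y_1}w(a,\gamma)\,dy
=\frac1{n!}\prod_{i=0}^{n-1}\frac{\Gamma(a+i\gamma)\,\Gamma(1+(i+1)\gamma)}{\Gamma(1+\gamma)}.
\end{equation}
The quotients $S(a+1,\gamma)/S(a,\gamma)$ and $S(a,\gamma+1)/S(a,\gamma)$ are polynomials. The next lemma is the type $B_n$ case of Opdam's shift relations \cite{O1}. We prove it with Heckman's construction of the shift operators \cite{H}.

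\begin{lemma}\label{lem:shift}
There are $Q_1,Q_2\in\cD_Y[a,\gamma]$ such that
\[
Q_1w(a+1,\gamma)=\frac{S(a+1,\gamma)}{S(a,\gamma)}\,w(a,\gamma),\qquad
Q_2w(a,\gamma+1)=\frac{S(a,\gamma+1)}{S(a,\gamma)}\,w(a,\gamma).
\]
\end{lemma}

\begin{proof}
It suffices to check the identities for large real $a$ and $\gamma$. Write $u_i=x_i^2$. Let $T_1,\dots,T_n$ be the Dunkl operators of type $B_n$ with multiplicity $a-\frac12$ on the short roots and $\gamma$ on the long roots. They commute, and they are skew-symmetric for the measure
\[
\mu=\prod_i|x_i|^{2a-1}\prod_{i<k}|x_i^2-x_k^2|^{2\gamma}\,dx
\]
on $\mathbb R^n$, see \cite{Du,dJ}. The image of $\mu$ in $Y$ is a constant multiple of $w(a,\gamma)\,dy$ on $\Omega$.

Let $\pi$ be either $\prod x_i$ or $\prod_{i<k}(x_i^2-x_k^2)$, and let $l$ be its degree. Then $\pi^2$ is $y_n$ or $\dd$. The polynomial $\pi$ transforms by a linear character, and it divides every polynomial which transforms by that character. Hence $G=\pi^{-1}\pi(T)$ preserves the invariants. It acts on them as a differential operator, so it defines an element of $\cD_Y[a,\gamma]$. Let $\beta$ be the constant $\pi(T)\pi$. For an invariant Schwartz function $g$, skew-symmetry gives
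\begin{equation}\label{eq:adj}
\int G(g)\,\pi^2\,\mu=(-1)^l\beta\int g\,\mu.
\end{equation}
Taking $g$ with compact support away from the mirrors, we see that the formal transpose of $G$ sends $\pi^2w$ to $(-1)^l\beta w$.

Now take $g=e^{-y_1}$. Then $g^{-1}\pi(T)g$ is a polynomial divisible by $\pi$ with leading term $(-2)^l\pi$. So $G(g)=(-2)^lg$, and \eqref{eq:adj} shows that $2^{-l}\beta$ is the required quotient of Selberg integrals.
\end{proof}

\begin{prop}\label{prop:line}
Let $\gamma=-c+\eps$ and $a=a_0+a_1\eps$ with $a_0,a_1\in\Q$. Assume that $a_1>0$, or that $a_1=0$ and $a_0\notin\Z$. Put $w_\pm=w(a\pm M,\gamma\pm M)$, with $M$ a large integer. The least $r$ such that $\eps^rw_-\in\cD_Rw_+$ is
\[
r_0=\lfloor n/d\rfloor+\#\{\,0\le i<n : a_0-ic\in\Z\,\}.
\]
\end{prop}

\begin{proof}
Let $S_\pm=S(a\pm M,\gamma\pm M)$. By \eqref{eq:selberg}, $S_+$ is holomorphic and nonzero at $\eps=0$, while $S_-$ has a pole of order exactly $r_0$. Iterating Lemma~\ref{lem:shift} gives $(S_+/S_-)w_-\in\cD_Rw_+$. Hence $r\le r_0$.

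For the converse, first regard $a$ and $\gamma$ as independent. For $h\in\C[y,(y_n\dd)^{-1}]$, put $I(hw)=\int_\Omega e^{-y_1}hw\,dy$. When $a$ and $\gamma$ have large real parts this integral converges, and integration by parts produces no boundary term. By Lemma~\ref{lem:shift}, $I(hw)$ extends to a meromorphic function on $\C^2$. Its poles lie on the lines $a+i\gamma\in\Z$ with $0\le i<n$, and $i\gamma\in\Z$ with $1\le i\le n$.

The line parametrized by $\eps$ is none of these. So we may restrict $I$ to it and extend $R$-linearly, and integration by parts remains valid. Suppose that $\eps^rw_-=Qw_+$ with $Q\in\cD_R$. Then $\eps^rS_-=I(Qw_+)$ is an $R$-linear combination of convergent integrals $I(hw_+)$ with $h\in\C[y]$. It is thus holomorphic at $\eps=0$, and $r\ge r_0$.
\end{proof}

\begin{theorem}\label{thm:imprim}
Let $n\ge2$, $e\geq1$ and $d\ge2$.

\noindent{\rm1.} Let $W=G(e,e,n)$ and $g=\gcd(d,e)$. Then
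\[
m_W(d)=\Bigl\lfloor\frac nd\Bigr\rfloor\ \text{ if }g=1,\qquad
m_W(d)=\Bigl\lfloor\frac nd\Bigr\rfloor+\Bigl\lceil\frac nd-\frac1g\Bigr\rceil\ \text{ if }g>1.
\]

\noindent{\rm2.} Let $W=G(pe,e,n)$ with $p\ge2$. Suppose that $d$ is even and that the congruence $ei+1\equiv d/2\pmod d$ is solvable, with least solution $i_0\ge0$. Then
\[
m_W(d)=\Bigl\lfloor\frac nd\Bigr\rfloor+\Bigl\lceil\frac{n-i_0}d\Bigr\rceil.
\]
In all other cases $m_W(d)=\lfloor n/d\rfloor$.
\end{theorem}

\begin{proof}
Allow $p\ge1$, and put $u_i=x_i^{pe}$ and $t=(x_1\cdots x_n)^p$. The functions $y_1,\dots,y_{n-1},t$ are coordinates on $X$, and $X\to Y$ is the cyclic cover $t^e=y_n$. Up to a constant, $\Delta=\dd$ if $p=1$ and $\Delta=t\dd$ if $p\ge2$.

Direct image by a finite map is exact and faithful, so by (N1) the nilpotency order may be computed on $Y$. By Lemma~\ref{lem:shift}, the module $\cD_Rw(a+M,\gamma+M')$ does not depend on $M,M'$ when both are large, and likewise when both are very negative. Thus Proposition~\ref{prop:line} computes the nilpotency orders of the summands below. We take $c=1/d$ and $s=\gamma-\frac12$.

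1. The direct image of $\cO_X$ is the sum of $\cO_Y$ and of the modules $\cO_Y[y_n^{-1}]\,y_n^{k/e}$ with $0<k<e$. We twist by $\dd^s$. The first summand contributes $\lfloor n/d\rfloor$, by \eqref{eq:opdam} for the symmetric group. Each of the others is generated by any of its elements $y_n^{k/e+M}$, and corresponds to $a=k/e$. It contributes
\[
\lfloor n/d\rfloor+\#\{0\le i<n: i/d\equiv k/e\bmod\Z\}.
\]
As $k$ varies, the nonempty sets of solutions $i\in\Z$ are the nonzero classes modulo $d$ consisting of multiples of $d/g$. There is none if $g=1$. If $g>1$, the class of $d/g$ has the most elements in $[0,n)$, namely $\lceil(n-d/g)/d\rceil$.

2. The direct image of $\cO_U\Delta^s$ is the sum of the modules $\cO\,y_n^{(s+k)/e}\dd^s$ on $\{y_n\dd\ne0\}$, where $k$ runs over the classes modulo $e$. Here $a=(s+k)/e$, so $a_1=1/e$. The condition $a_0-ic\in\Z$ becomes
\[
\frac12+\frac{ei+1}d\in k+e\Z.
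\]
It holds for some $k$ exactly when $d$ is even and $ei+1\equiv d/2\pmod d$. Two such values of $i$ give the same $k$ exactly when they are congruent modulo $d$. The class of $i_0$ has the most elements in $[0,n)$.
\end{proof}

\begin{remark}
For $G(2,2,n)$, $G(2,1,n)$ and $G(e,e,2)$, the theorem agrees with \eqref{eq:opdam} in types $D_n$, $B_n$ and $I_2(e)$. We shall need the following values:
\begin{equation}\label{eq:small}
\begin{aligned}
b_{G(3,3,3)}&=\Psi_2\Psi_3^2\Psi_6, &
b_{G(4,4,3)}&=\Psi_2^2\Psi_3\Psi_4\Psi_8,\\
b_{G(3,3,4)}&=\Psi_2^2\Psi_3^2\Psi_4\Psi_6\Psi_9, &
b_{G(4,2,3)}&=\Psi_2^3\Psi_3\Psi_6\Psi_{10},\\
b_{G(3,3,5)}&=\Psi_2^2\Psi_3^3\Psi_4\Psi_5\Psi_6\Psi_9\Psi_{12}.
\end{aligned}
\end{equation}
\end{remark}

\section{The contribution of the origin}\label{sec:origin}

In this section $W$ is irreducible, $n\ge2$, and all reflections have order two, so that $\Delta=J^2$. Let $z$ be the order of the centre of $W$. For a parabolic subgroup $P$ with $N_P$ reflections we put
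\[
\delta_P=2cN_P-n_P.
\]
In particular $\delta_W=\alpha\deg\Delta-\sum d_i$, and $z$ divides every $d_i$.

We call the loops $\theta\mapsto e^{2\pi i\theta/z}v$, $0\le\theta\le1$, the \emph{central loops} of $X$. Their monodromy on $\cL$, and hence on every subquotient of $\cM$, is the scalar $\exp(2\pi i\delta_W/z)$. We say that $c$ is \emph{resonant} if $\delta_W\in z\Z$. This is equivalent to $\lambda^{2N_W/z}=1$, so it depends only on $d$.

Let $\bar X=\PP(V)/W$, and let $\bar U\subset\bar X$ be the image of $U$. It is an affine variety of dimension $n-1$. In the resonant case $\cL$ and $\cG_r$ descend to sheaves $\bar\cL$ and $\bar\cG_r$. Concretely, one descends from $V\smallsetminus\{0\}$ to $\PP(V)$ and takes $W$-invariants in the direct image. We shift $\bar\cG_r$ so that it is perverse, and it is then pure of weight $n-1+r$. Put
\[
H_W=H^{n-1}(\bar U,\bar\cL)
\]
in the resonant case, and $H_W=0$ otherwise.

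The Milnor fibre $F=\Delta^{-1}(1)\subset X$ has a monodromy of finite order, with quotient $\bar U$. The groups $H^i(\bar U,\bar\cL)$ are the eigenspaces of $H^i(F,\C)$ for $\lambda$ or for $\bar\lambda$, according to the sign convention. We write $\chi_\lambda$ for the alternating sum of the dimensions of these eigenspaces.

\begin{prop}\label{prop:origin}
Write $m=m_W(d)$ and $m'=m'_W(d)$.

\noindent{\rm(a)} If $H_W=0$, then $m=m'$. Otherwise let $n-1+q$ be the highest weight of $H_W$. Then $0\le q\le m'$ and $m=\max(m',q+1)$. In all cases $m\le m'+1$.

\noindent{\rm(b)} If $m'=0$, then $\dim H_W=|\chi_\lambda|$. Thus $m=1$ if $\chi_\lambda\ne0$, and $m=0$ otherwise.

\noindent{\rm(c)} Suppose that $c$ is resonant, $m'\ge1$, $\HH^0(\bar X,\bar\cG_{m'})\ne0$ and $\HH^1(\bar X,\bar\cG_{m'-1})=0$. Then $m=m'+1$.
\end{prop}

\begin{proof}
(a) If $c$ is not resonant, no subquotient of $\cM$ is supported at the origin, and $m=m'$ by Corollary~\ref{cor:local}. Assume $c$ resonant. The largest quotient of $\cM$ supported at the origin is its stalk in degree $0$. By homogeneity and the Gysin sequence, this stalk is
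\[
H^n(U,\cL)\simeq H_W(-1).
\]
If it is nonzero, its highest weight is $n+q+1$, so $m\ge q+1$. Conversely, if $m>m'$, then $\cG_m$ is a quotient of $\cM$ supported at the origin. Hence $H_W\ne0$ and $m=q+1$. Finally, $\HH^i(\bar X,\bar\cG_r)$ is pure of weight $n-1+r+i$, and $\bar\cG_r=0$ for $r>m'$. This gives $0\le q\le m'$.

(b) In the nonresonant case both sides vanish. In the resonant case the hypothesis says that the direct image of $\bar\cL$ in $\bar X$ equals its intermediate extension. The same holds for the dual local system. So cohomology and compactly supported cohomology agree, and by Artin vanishing and duality they are concentrated in degree $n-1$.

(c) Let $\mathcal K$ be the step of the weight filtration on $\bar X$ just below the top. There is an exact sequence
\[
H_W\longrightarrow\HH^0(\bar X,\bar\cG_{m'})\longrightarrow\HH^1(\bar X,\mathcal K).
\]
The middle term has weight $n-1+m'$. By hypothesis the weights of the last term are at most $n-2+m'$. So the first map is onto, and $q=m'$.
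\end{proof}

\subsection*{Logarithmic forms}
Let $c$ be resonant, and let $g$ be a homogeneous $W$-invariant polynomial of degree $\delta_W$. The form $gJ\Delta^{-\alpha}dx$ has degree $0$. Its contraction with the Euler field is a form $\omega_g$ of top degree on $\bar U$ with values in $\bar\cL$.

Write $\ord_Pg$ for the order of vanishing of $g$ along $V^P$. We call $g$ \emph{logarithmic} if
\begin{equation}\label{eq:log}
\ord_Pg\ge\delta_P\quad\text{for every proper irreducible parabolic subgroup }P.
\end{equation}
The Taylor coefficients of $g$ transverse to $V^P$ are $P$-invariant. So if $g$ vanishes on $V^P$, then $\ord_Pg$ is at least the smallest degree of $P$.

\begin{lemma}\label{lem:log}
The map $g\mapsto[\omega_g]$ is an isomorphism from the space of logarithmic invariants onto the last step $F^{n-1}H_W$ of the Hodge filtration. The class $[\omega_g]$ lies in the part of weight $n-1$ if and only if all the inequalities \eqref{eq:log} are strict.
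\end{lemma}

\begin{proof}
The wonderful model of De Concini and Procesi \cite{DP} is a $W$-equivariant normal crossing compactification of the complement of the mirrors in $\PP(V)$. Its boundary divisors correspond to the proper irreducible parabolic subgroups. If $t$ is a local equation of the divisor of $P$, then $\omega_g$ behaves like $t^\nu\,dt/t$ with
\[
\nu=\ord_Pg+N_P+n_P-2\alpha N_P=\ord_Pg-\delta_P.
\]
For a unitary local system, the last step of the Hodge filtration in middle degree is the space of top forms whose exponents $\nu$ are all nonnegative. Such a form has lowest weight exactly when its residues vanish, that is, when all $\nu$ are positive \cite{Ti}. A $W$-invariant top form is $\omega_g$ for an invariant $g\in\C[U]$ of degree $\delta_W$. The condition along a mirror reads $\ord_Pg\ge2c-1>-1$, so it forces $g$ to be a polynomial.
\end{proof}

\subsection*{Monodromy on the strata}
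Each $\cG_r$ is a direct sum of intersection complexes of local systems on the strata. Let $\cF_{P,r}$ be the local system on the stratum of $P$. It is zero for $r>m_P(d)$. If $r=m_P(d)>m'_P(d)$, the proof of Proposition~\ref{prop:origin}(a) identifies its fibre with the quotient of highest weight of $H^{n_P}(U_P,\cL)$. This identification does not require $P$ to be irreducible.

\begin{lemma}\label{lem:mono}
Let $c$ be resonant, let $P$ have rank $n-1$, and let $r=m_P(d)>m'_P(d)$. Let $\zeta$ be a $P$-invariant linear coordinate on $V$, nonzero on the line $V^P$. Assume that $\delta_P\in\Z$, and that the fibre of $\cF_{P,r}$ is spanned by the classes of the forms $gJ_P\Delta_P^{-\alpha}dx$, with $g$ a $P$-invariant of degree $\delta_P$.

If the normalizer $N_W(P)$ fixes no nonzero function $g\,\zeta^{\delta_W-\delta_P}$, then the monodromy of $\cF_{P,r}$ around the origin does not have the eigenvalue $1$.
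\end{lemma}

\begin{proof}
Near $V^P\smallsetminus\{0\}$ we have, up to a constant, $J=J_P\,\zeta^{N_W-N_P}u$. Here $u$ is an $N_W(P)$-invariant unit equal to $1$ on the line. Since $J\Delta^{-\alpha}=J^{-2c}$, we get
\[
gJ_P\Delta_P^{-\alpha}\,dx\wedge\frac{d\zeta}\zeta
=g\,\zeta^{\delta_W-\delta_P}\cdot u^{2c}J\Delta^{-\alpha}\,dx\wedge d\zeta.
\]
The forms $gJ_P\Delta_P^{-\alpha}dx$ do not depend on $\zeta$, so they give horizontal sections on $V^P\smallsetminus\{0\}$. The form $d\zeta/\zeta$ and the last factor on the right are invariant under the normalizer. Hence $\cF_{P,r}$ is a quotient of the local system associated with the action of the finite cyclic group $N_W(P)/P$ on the functions $g\,\zeta^{\delta_W-\delta_P}$.
\end{proof}

\section{The exceptional groups}\label{sec:exc}

The discriminants of $G_{12}$, $G_{13}$ and $G_{22}$ are the plane curve singularities $E_6$, $E_7$ and $E_8$. By the classical formula for quasi-homogeneous isolated singularities, $b_W=(s+1)\prod(s+\frac12+\frac kh)$. Here $h$ is the Coxeter number and $k$ runs over the exponents of the corresponding root system.

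For the six other groups in \eqref{eq:list} we use the following published results.

\smallskip\noindent(E1) The maximal parabolic subgroups are as follows \cite[Appendix C]{OT}, \cite{Ta}.
\begin{center}\small
\begin{tabular}{l|l|l}
$W$ & degrees & maximal parabolic subgroups\\\hline
$G_{24}$ & $4,6,14$ & $A_2$, $B_2$\\
$G_{27}$ & $6,12,30$ & $A_2$, $B_2$, $I_2(5)$\\
$G_{29}$ & $4,8,12,20$ & $A_1A_2$, $A_3$, $B_3$, $G(4,4,3)$\\
$G_{31}$ & $8,12,20,24$ & $A_1A_2$, $A_3$, $G(4,2,3)$\\
$G_{33}$ & $4,6,10,12,18$ & $A_1A_3$, $A_4$, $D_4$, $G(3,3,4)$\\
$G_{34}$ & $6,12,18,24,30,42$ & $A_1A_4$, $A_2A_3$, $A_5$, $D_5$,\\
&& $A_1G(3,3,4)$, $G(3,3,5)$, $G_{33}$
\end{tabular}
\end{center}
In these groups, the irreducible parabolic subgroups of a given type other than $A_k$ form a single conjugacy class. So do the parabolic subgroups of type $A_2A_2$ in $G_{34}$.

\smallskip\noindent(E2) The normalizer of $G(3,3,3)$ acts on its fixed space as $G_4$ in $G_{33}$, and as $G_{26}$ in $G_{34}$. The degrees of these two groups are $4,6$ and $6,12,18$. The normalizer of $D_4$ in $G_{33}$ acts on its fixed line as the cyclic group of order $6$. See \cite{MT}.

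\smallskip\noindent(E3) The zeta function $Z(T)=\prod_\lambda(1-\lambda T)^{\chi_\lambda}$ is given below \cite{DL}. We add the list of resonant denominators, which comes from the condition $\lambda^{2N_W/z}=1$.
\begin{center}\small
\begin{tabular}{l|l|c|l}
$W$ & $Z(T)$ & $2N_W/z$ & resonant $d>2$\\\hline
$G_{24}$ & $(1-T^3)(1-T^7)$ & $21$ & $6,14,42$\\
$G_{27}$ & $(1-T^3)(1-T^{15})$ & $15$ & $6,10,30$\\
$G_{29}$ & $(1-T^4)/(1-T^{20})$ & $20$ & $4,5,10,20$\\
$G_{31}$ & $(1-T^5)(1-T^6)/\bigl((1-T^{10})(1-T^{15})\bigr)$ & $30$ & $3,5,6,10,15,30$\\
$G_{33}$ & $(1-T^5)(1-T^9)$ & $45$ & $6,10,18,30,90$\\
$G_{34}$ & $(1-T^6)/(1-T^{42})$ & $42$ & $3,6,7,14,21,42$
\end{tabular}
\end{center}

\smallskip\noindent(E4) For each of the six groups, $H^{n-1}(\bar U,\C)\ne0$ \cite{L,CM}.

\smallskip\noindent(E5) The characteristic polynomial of the monodromy on $H_{n-1}(F,\Q)$ is $\Phi_1\Phi_5\Phi_{10}\Phi_{15}$ for $G_{31}$, and $\Phi_1\Phi_3\Phi_5\Phi_9$ for $G_{33}$. Here $\Phi_k$ is the $k$-th cyclotomic polynomial. These groups are computed in \cite{CM,G} as homology groups of the braid group, which is legitimate because $U$ is aspherical \cite{Be}.

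\smallskip
The space in (E4) is contained in the top cohomology of the complement of a projective arrangement, so it is pure of weight $2(n-1)$. Proposition~\ref{prop:origin}(a) gives $m_W(2)\ge n$, and by induction on the rank it gives $m_W(2)\le n$. Thus $m_W(2)=n$.

For $d>2$, we compute $m'_W(d)$ from (E1), \eqref{eq:opdam}, \eqref{eq:small} and Corollary~\ref{cor:local}(b), treating $G_{33}$ before $G_{34}$. If $d$ is not resonant, then $m_W(d)=m'_W(d)$. If $m'_W(d)=0$, then Proposition~\ref{prop:origin}(b) and (E3) give $m_W(d)$. Seven pairs $(W,d)$ remain:
\[
(G_{29},4),\ (G_{31},3),\ (G_{31},6),\ (G_{31},10),\ (G_{33},6),\ (G_{34},6),\ (G_{34},3).
\]
In each case we take $c=1/d$.

\subsection*{Types $G_{29}$ and $G_{31}$}
The reflection with root $(1,1,1,1)$ generates $G_{29}$ together with $G(4,4,4)$, and it generates $G_{31}$ together with $G(4,2,4)$. The classical polynomials
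\begin{align*}
f_4&=\textstyle\sum_i x_i^4-12x_1x_2x_3x_4,\\
f_8&=\textstyle\sum_i x_i^8+14\sum_{i<k}x_i^4x_k^4+168(x_1x_2x_3x_4)^2
\end{align*}
are invariant under $G_{29}$, and $f_8$ is invariant under $G_{31}$.

\begin{assertion}
We have $m_{G_{29}}(4)=2$, $m_{G_{31}}(10)=2$ and $m_{G_{31}}(3)=m_{G_{31}}(6)=1$.
\end{assertion}

\begin{proof}
In all four cases $m'=1$.

For $G_{29}$ and $c=\frac14$ we have $\delta_W=16$. The only positive values of $\delta_P$ in \eqref{eq:log} are $\frac32$ for $B_3$ and $3$ for $G(4,4,3)$. The smallest degrees of these groups are $2$ and $3$. So an invariant of degree $16$ is logarithmic as soon as it vanishes on their two fixed lines. For each of the two lines choose a nonzero linear combination of $f_4^2$ and $f_8$ vanishing on it, and let $g$ be the product of these combinations.

The plane $x_3=x_4=0$ is the fixed space of a subgroup $B_2$, for which $\delta_P=0$. On this plane $f_4=x_1^4+x_2^4$ and $f_8-f_4^2=12x_1^4x_2^4$, so $g$ does not vanish on it identically. By Lemma~\ref{lem:log}, $H_W$ has a weight greater than $n-1$. Proposition~\ref{prop:origin}(a) gives $m=2$.

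For $G_{31}$ and $c=\frac1{10}$ we have $\delta_W=8$. All the numbers $\delta_P$ in \eqref{eq:log} are negative, except that $\delta_P=0$ for $G(4,2,3)$, the stabilizer of $(1,0,0,0)$. So $f_8$ is logarithmic, and it does not vanish at this point. Again $m=2$.

For $d=3$ and $d=6$ the number $\lambda$ has order $6$ and $3$ respectively. By (E5), $H_{G_{31}}=0$, so $m=1$.
\end{proof}

\subsection*{Type $G_{33}$}

\begin{assertion}\label{ass:33}
We have $m_{G_{33}}(6)=1$.
\end{assertion}

\begin{proof}
Here $m'=1$ and $\delta_W=10$, and $\dim H_W=1$ by (E5). The nonnegative values of $\delta_P$ in \eqref{eq:log} are $0$ for $G(3,3,3)$ and $D_4$, and $2$ for $G(3,3,4)$.

The invariants of degree $10$ form a space of dimension $2$ for $G_{33}$, and of dimension $1$ for $G_4$. By (E2), some nonzero invariant $g$ of degree $10$ vanishes on the fixed plane of $G(3,3,3)$. This plane contains the fixed line of $G(3,3,4)$, along which $g$ therefore has order at least $3$. Since $6$ does not divide $10$, (E2) shows that $g$ also vanishes on the fixed line of $D_4$.

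Thus all the inequalities \eqref{eq:log} are strict. By Lemma~\ref{lem:log} the line $H_W$ has weight $n-1$, and $m=1$.
\end{proof}

\subsection*{Type $G_{34}$}
Let $\omega=e^{2\pi i/3}$. The $126$ mirrors are given by the $45$ forms $x_i-\omega^ax_k$ and the $81$ forms
\[
\frac1{\sqrt{-3}}\bigl(x_1+\omega^{a_2}x_2+\dots+\omega^{a_6}x_6\bigr),\qquad\textstyle\sum a_i\equiv0\pmod3.
\]
The group permutes these forms up to sixth roots of unity, so the sums $p_{6k}=\sum_H\ell_H^{6k}$ are invariant. Let $\Sigma=\{x_4=x_5=x_6=0\}$ and $\Pi=\Sigma\cap\{x_3=0\}$. These are the fixed spaces of $G(3,3,3)$ and $G(3,3,4)$. The plane $\Pi$ is one of the twelve mirrors of order $3$ of $G_{26}$ in $\Sigma$.

The points
\begin{align*}
v_1&=(1,-1,0,0,0,0),& v_2&=\sqrt{-3}\,(1,0,0,0,0,0),\\
v_3&=\sqrt{-3}\,(1,1,0,0,0,0),& v_4&=(1,1,-1,-1,0,0)
\end{align*}
lie on $45$, $30$, $19$ and $20$ mirrors respectively. The stabilizers of $v_1$, $v_2$ and $v_4$ are $G_{33}$, $G(3,3,5)$ and $D_5$. At all four points the nonzero values of $\ell_H^6$ belong to $\{1,-27,64,729\}$, and so are congruent to $1$ modulo $7$. Consequently, for every $k\ge1$,
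\begin{equation}\label{eq:mod7}
\bigl(p_{6k}(v_1),\dots,p_{6k}(v_4)\bigr)\equiv(81,96,107,106)\equiv(4,5,2,1)\pmod7.
\end{equation}

\begin{lemma}\label{lem:34}
{\rm(a)} The restriction map $\rho:\C[V]^W\to\C[\Sigma]^{G_{26}}$ is onto.

\noindent{\rm(b)} Let $c\le\frac16$ be resonant. An invariant $g$ of degree $\delta_W$ which vanishes on $\Pi$ and at $v_4$ is logarithmic.
\end{lemma}

\begin{proof}
(a) By \eqref{eq:mod7}, the values of $p_6^3$, $p_6p_{12}$, $p_{18}$ at $v_1,v_2,v_3\in\Sigma$ form, modulo $7$, the matrix with rows $(a^3,a^2,a)$ for $a=4,5,2$. This matrix is invertible. So $\rho$ is injective in degree $18$, and hence in degrees $6$ and $12$. Both rings have dimensions $1,2,3$ in degrees $6,12,18$, and the target is generated in these degrees.

(b) Each $\delta_P$ increases with $c$. For $c=\frac16$, the positive values of $\delta_P$ in \eqref{eq:log} are
\[
\tfrac53\ \text{for }D_5,\qquad2\ \text{for }G(3,3,4),\qquad5\ \text{for }G(3,3,5),\qquad10\ \text{for }G_{33}.
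\]
The first two conditions hold because $g$ vanishes on the fixed spaces. For the last two, $\Pi/V^P$ is a line in $V/V^P$, and the transverse Taylor coefficients of $g$ vanish on it. So it suffices to show that no nonzero homogeneous $P$-invariant of degree less than $\delta_P$ vanishes on this line.

For $G(3,3,5)$ these invariants are the multiples of $1$ and of $x_2^3+\dots+x_6^3$, and the claim is clear. For $G_{33}$ they are the multiples of $1$, $h_4$, $h_6$ and $h_4^2$, where $h_4$ and $h_6$ are the first two basic invariants. On $\Pi$ we have $p_6=12(x_1^6-10x_1^3x_2^3+x_2^6)$. Substituting $x_1=y+t$ and $x_2=y-t$ gives
\[
p_6=12\,(12t^6+60t^2y^4-8y^6).
\]
Hence neither $h_4$ nor $h_6$ vanishes on the line.
\end{proof}

\begin{assertion}
We have $m_{G_{34}}(6)=2$.
\end{assertion}

\begin{proof}
First take $c=\frac17$, so that $\delta_W=30$. Since $m'_W(7)=0$, Proposition~\ref{prop:origin}(b) and (E3) give $\dim H_W=1$. The kernel of $\rho$ in degree $30$ has dimension $7-5=2$. By Lemmas~\ref{lem:log} and~\ref{lem:34}(b), its elements cannot all vanish at $v_4$. Choose $h$ in this kernel with $h(v_4)\ne0$.

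Now take $c=\frac16$, so that $\delta_W=36$. By Assertion~\ref{ass:33}, $m'=1$. The product of the cubes of the equations of the twelve mirrors of order $3$ is a $G_{26}$-invariant of degree $36$. By Lemma~\ref{lem:34}(a) it is the restriction of an invariant $g_0$. By \eqref{eq:mod7}, $p_6(v_4)\ne0$. So there is a scalar $\kappa$ such that $g=g_0-\kappa\,p_6h$ vanishes at $v_4$.

The invariant $g$ vanishes on $\Pi$, so it is logarithmic. It does not vanish identically on $\Sigma$, and $\delta_P=0$ for $P=G(3,3,3)$. Lemma~\ref{lem:log} and Proposition~\ref{prop:origin}(a) give $m=2$.
\end{proof}

\begin{assertion}
We have $m_{G_{34}}(3)=4$.
\end{assertion}

\begin{proof}
Take $c=\frac13$. The proper parabolic subgroups satisfy $m_P(3)\le2$, except $G(3,3,5)$, for which $m_P(3)=3$. So $m'=3$, and outside the origin $\cG_3$ is supported on the image of the line through $v_2$. Since $p_6(v_2)\ne0$, the isotropy group in $\C^*$ of the image of $v_2$ is the centre of $W$. Hence $\bar\cG_3$ is a nonzero sheaf supported at one point. By Proposition~\ref{prop:origin}(c) it remains to prove that $\HH^1(\bar X,\bar\cG_2)=0$.

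Only strata of positive dimension in $\bar X$ can contribute. They belong to subgroups of rank at most $4$ with $m_P(3)\ge2$, that is, to
\[
A_1G(3,3,3),\qquad G(3,3,4),\qquad A_2A_2,\qquad G(3,3,3).
\]
The first three strata are curves in $\bar X$, and the last is a surface. By duality, the contribution of a curve vanishes if the dual local system $\cF_{P,2}^\vee$ has no nonzero global section. The contribution of the surface is dual to an intersection cohomology group in degree $1$. That group embeds in the first cohomology of the stratum in $X$ with coefficients in $\cF_{P,2}^\vee$.

We shall use twice the fact that $\delta_{G_{33}}=25$ is odd. It implies that the central loops of $G_{33}$ act as $-1$ on all the local systems $\cF_{P,r}$ near the stratum of $G_{33}$.

\smallskip\noindent\emph{The stratum of $A_1G(3,3,3)$.} Near this stratum $\cM$ is an external product. The factor attached to $A_1$ has no subquotient supported at $0$, because $\lambda\ne1$. So $\cF_{P,2}=0$.

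\smallskip\noindent\emph{The stratum of $G(3,3,4)$.} This subgroup is contained in $G_{33}$, whose central loop acts as $-1$. There is no nonzero global section.

\smallskip\noindent\emph{The stratum of $A_2A_2$.} The discriminant of $A_2$ is a cusp, so $H_{A_2}$ is a line. We have $\delta_{A_2}=0$, and by Lemma~\ref{lem:log} this line is spanned by $[\omega_1]$. By the K\"unneth formula, Lemma~\ref{lem:mono} applies to $A_2A_2\subset A_5$, with $\delta_P=0$ and $\delta_{A_5}=5$. The element of $A_5$ which exchanges the two factors sends $\zeta^5$ to $-\zeta^5$. Again there is no nonzero global section.

\smallskip\noindent\emph{The stratum of $P=G(3,3,3)$.} Here $m_P(3)=2$ and $m'_P(3)=1$. As in the proof of Proposition~\ref{prop:origin}(c), the quotient of highest weight of $H_P$ embeds in $\HH^0(\bar X_P,\bar\cG_1)$. This last space is a sum of copies of $H_{A_2}(-1)$, so it equals its own $F^2$. By strictness of the Hodge filtration, $F^2H_P$ maps onto the quotient. By Lemma~\ref{lem:log}, the quotient is therefore spanned by classes of invariants of degree $\delta_P=3$.

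We apply Lemma~\ref{lem:mono} to $P\subset G(3,3,4)$, with $\delta_{G(3,3,4)}=8$. In the standard coordinates $(x_1,x_2,x_3,\zeta)$ of that group, the element $\operatorname{diag}(\omega^{-1},1,1,\omega)$ normalizes $P$. It multiplies
\[
(x_1^3+x_2^3+x_3^3)\,\zeta^5\quad\text{by }\omega^2,\qquad x_1x_2x_3\,\zeta^5\quad\text{by }\omega.
\]
So the monodromy around the stratum of $G(3,3,4)$ does not have the eigenvalue $1$.

In $G_{34}$, the traces of the mirrors on $\Sigma$ are the $21$ mirrors of $G_{26}$. The fundamental group of the stratum of $P$ is therefore the braid group of $G_{26}$, which is the Artin group of type $B_3$ \cite{BMR}. It has generators $\sigma_1,\sigma_2,\tau$, where the $\sigma_i$ are loops around the mirrors of order $3$ and $\tau$ commutes with $\sigma_1$. The element $\xi=(\sigma_1\sigma_2)^3$ commutes with $\sigma_1$ and $\sigma_2$. It is the central loop of the parabolic subgroup $G_4$ of $G_{26}$, whose fixed line is the line of $G_{33}$. Thus $\sigma_1-1$ and $\xi-1$ are invertible on the fibre of $\cF_{P,2}^\vee$.

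Let $\varphi$ be a $1$-cocycle with values in this fibre. For commuting elements $a,b$ one has $(a-1)\varphi(b)=(b-1)\varphi(a)$. After subtracting a coboundary we may assume $\varphi(\sigma_1)=0$. It follows that $\varphi(\tau)=\varphi(\xi)=0$, and then that $\varphi(\sigma_2)=0$. So the first cohomology group vanishes.
\end{proof}

The seven remaining pairs are now settled, and we obtain the following.

\begin{theorem}\label{thm:exc}
The Bernstein--Sato polynomials of the discriminants of the groups \eqref{eq:list} are
\begin{align*}
b_{G_{12}}&=\Psi_2\Psi_3\Psi_{12},\qquad b_{G_{13}}=\Psi_2^2\Psi_{18},\qquad b_{G_{22}}=\Psi_2\Psi_{30},\\
b_{G_{24}}&=\Psi_2^3\Psi_3\Psi_4\Psi_6\Psi_{14},\\
b_{G_{27}}&=\Psi_2^3\Psi_3\Psi_4\Psi_5\Psi_6\Psi_{10}\Psi_{30},\\
b_{G_{29}}&=\Psi_2^4\Psi_3\Psi_4^2\Psi_5\Psi_6\Psi_8\Psi_{10}\Psi_{20},\\
b_{G_{31}}&=\Psi_2^4\Psi_3\Psi_4\Psi_5\Psi_6\Psi_{10}^2\Psi_{30},\\
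b_{G_{33}}&=\Psi_2^5\Psi_3^2\Psi_4^2\Psi_5\Psi_6\Psi_9\Psi_{10}\Psi_{18},\\
b_{G_{34}}&=\Psi_2^6\Psi_3^4\Psi_4^2\Psi_5\Psi_6^2\Psi_7\Psi_8\Psi_9\Psi_{10}\Psi_{12}\Psi_{14}\Psi_{18}\Psi_{21}\Psi_{42}.
\end{align*}
Together with \eqref{eq:opdam}, Corollary~\ref{cor:local}{\rm(b)} and Theorem~\ref{thm:imprim}, this determines $b_W$ for every finite complex reflection group. \qed
\end{theorem}

\begin{cor}\label{cor:fail}
Let $W$ be $G(e,e,n)$ with $e,n\ge3$, or one of $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$, $G_{34}$. Then $b_W$ is a proper divisor of the product in \eqref{eq:opdam}.
\end{cor}

\begin{proof}
For the exceptional groups, compare Theorem~\ref{thm:exc} with the degrees in (E1). The degrees of $G(e,e,n)$ are $e,2e,\dots,(n-1)e,n$. The number of them divisible by $d$ is
\[
\lfloor n/d\rfloor+\sum_{0<k<e}\#\{0\le i<n: i/d\equiv k/e\bmod\Z\}.
\]
By the proof of Theorem~\ref{thm:imprim}, $m_W(d)$ is obtained by replacing the sum with its largest term. For $d=e$, the terms $k=1$ and $k=2$ are both nonzero.
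\end{proof}

\end{document}
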